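\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bL}{\mathbf{L}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbU}{\mathbb{U}}
\newcommand{\bbW}{\mathbb{W}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\tg}{\operatorname{tag}}
\newcommand{\lab}{\operatorname{lab}}
\newcommand{\rest}{\mathord{\upharpoonright}}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheoremstyle{numfirst}{\topsep}{\topsep}{\upshape}{}{\bfseries}{.}{ }{\thmnumber{#2 }\thmname{#1}}
\theoremstyle{numfirst}
\newtheorem{df}[thrm]{Definition}
\newtheorem{remark}[thrm]{Remark}

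\begin{document}

\title{One inaccessible suffices for projective measure without projective Baire}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
From one inaccessible cardinal we obtain a forcing extension of $\bL$ in which every projective set is universally measurable and some lightface $\Delta^1_3$ filter on $\omega$ lacks the property of Baire. This determines the consistency strength of projective measure without projective Baire, answering a question of Friedman and Schrittesser.
\end{abstract}

We identify $2^\omega$ with $\mathcal P(\omega)$ and call its elements \emph{reals}. A set of reals is \emph{universally measurable} if it is measurable with respect to every Borel probability measure. Ideals on $\omega$ are assumed to contain the finite sets, and filters the cofinite sets. A proper ideal or filter has the property of Baire exactly when it is meager.

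Larson and Shelah \cite{LS} coded subsets of $\omega_1$ by reals over $\bL$ to make all universally measurable sets $\boldsymbol{\Delta}^1_2$. They also drew attention to the question of how far universal measurability constrains category. The standard obstacle is a medial limit, whose null sets form a universally measurable nonmeager ideal. Consistently there is no such ideal \cite{La}. Here we construct a nonmeager ideal which is simply definable, in a model where all definable sets are universally measurable.

Solovay \cite{So} used an inaccessible cardinal to give all projective sets both regularity properties, and Shelah \cite{Sh1} proved that the inaccessible is needed for measurability. If all $\boldsymbol{\Sigma}^1_2$ sets are measurable, then they all have the property of Baire \cite{Ba,RS}. Shelah \cite{Sh2} showed that the corresponding implication for all sets of reals is not provable in $\ZF+\DC$, using a counterexample which is not projective. The projective case was settled by Friedman and Schrittesser \cite{FS}. From a Mahlo cardinal they obtained a model in which every set of reals definable from a countable sequence of ordinals is measurable, and some $\Delta^1_3$ set lacks the property of Baire. The first open question in their memoir (Section 1.2) asks for the exact consistency strength of this theory. Our main theorem answers it.

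\begin{thrm}\label{main}
Suppose that $\bV=\bL$ and that there is an inaccessible cardinal. Then there is a forcing extension in which
\begin{enumerate}
\item every set of reals definable from a countable sequence of ordinals is universally measurable, and
\item there is a nonmeager proper filter on $\omega$ which is lightface $\Delta^1_3$.
\end{enumerate}
\end{thrm}

Shelah's theorem in \cite{Sh1} says that if all $\boldsymbol{\Sigma}^1_3$ sets are measurable, then $\omega_1$ is inaccessible in $\bL$. So we have the following.

\begin{cor}
The following are equiconsistent over $\ZFC$.
\begin{enumerate}
\item There is an inaccessible cardinal.
\item All projective sets are Lebesgue measurable, and some projective set lacks the property of Baire.
\item All sets of reals definable from countable sequences of ordinals are Lebesgue measurable, and some $\Delta^1_3$ set lacks the property of Baire.
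\end{enumerate}
\end{cor}

By \cite{Ba,RS}, the complexity $\Delta^1_3$ is optimal. The $\bL(\bbR)$ of our model shows in addition that, in $\ZF+\DC$, a nonmeager filter does not yield a nonmeasurable set. Ultrafilters and rapid filters do (see \cite{Ta}).

Several ideas come from earlier work. The forcing of Section \ref{forcesec} is a simplified form of Jensen coding \cite{BJW}, and its soundness requirement is David's trick \cite{Da}. Friedman and Schrittesser use both, and they also code each real at generically chosen places. The use of unbounded reals to amalgamate over random reals is due to Shelah \cite{Sh2}. Our form of it is close to the one Horowitz and Shelah use for mad families \cite{HS}. The main differences from \cite{FS} are that all of our coding partial orders belong to $\bL$, and that the final model is an intermediate model of a single product.

\section{Outline of the proof}\label{outlinesec}

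Throughout, $\kappa$ is the least inaccessible cardinal of $\bL$. Unless we say otherwise, cardinals and their successors are those of $\bL$. The letters $\theta,\lambda,\mu,\nu,\rho$ denote uncountable cardinals below $\kappa$, and $\theta$ is always a successor cardinal.

We build a set $A\subseteq\kappa$ and an ideal $I$ in $\kappa$ stages. To record the truth value of ``$z\in I$'' we add countably many \emph{codes}. These are functions on a tail of $\kappa$ which can be recovered from a bounded piece, and hence from a real once $\kappa$ is $\omega_1$. We keep only the codes whose indices lie in a pattern determined by $z$ and the truth value. The codes we keep destroy certain stationary sets. The stationary sets belonging to the discarded codes survive, and this rules out false records. For measurability we split the codes into a highly distributive upper part and a small lower part. The upper part is independent of any given random real, and the lower part is absorbed by a collapse.

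As usual, we speak as if generic filters exist in some outer universe. A partial order in a model $N$ is \emph{small} if it has size less than $\kappa$ there. A set of ordinals is \emph{small over} $N$ if it lies in an extension of $N$ by a small partial order. Generic filters are treated as sets of ordinals when convenient. We use the following standard facts about models of $\ZFC$ (see Chapters 15, 16 and 26 of \cite{Je}).

\begin{itemize}
\item[(F1)] Let $G\subseteq P$ be $N$-generic, and let $a=\dot a_G$ be a set of ordinals. Then $N[a]$ is an extension of $N$ by the complete algebra generated by the Boolean values of the statements $\xi\in\dot a$, and $N[G]$ is a generic extension of $N[a]$. Both forcings have dense subsets of size at most $|P|$.
\item[(F2)] Let $N'$ be a generic extension of $N$, and let $H$ be $N'$-generic for a partial order in $N$. Then $N[H]\cap N'=N$. If $k,a\in N[H]$ are sets of ordinals and $a$ is small over $N[k]$, then $a$ is small over $N'[k]$. (Both statements follow from the product lemma.)
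\item[(F3)] Let $G$ be $N$-generic, let $a\in N[G]$ be a set of ordinals, and let $H$ be $N[a]$-generic for a partial order in $N$. Then $G$ can be rechosen so that $G\times H$ is $N$-generic, while $a\in N[G]$ and any given statement about $G$ and $a$ remains true in $N[G]$. (Force over $N[a][H]$ with the quotient, below a suitable condition.)
\item[(F4)] If $|P|\leq|\alpha|$ and $\alpha$ is infinite, then $P\times\Col(\omega,\alpha)$ is forcing equivalent to $\Col(\omega,\alpha)$.
\end{itemize}

For category we use Talagrand's criterion \cite{Ta}.

\begin{thrm}\label{tal}
A proper ideal $I$ on $\omega$ is nonmeager if and only if, for every partition of $\omega$ into finite intervals, some member of $I$ contains infinitely many of the intervals.
\end{thrm}

\begin{remark}\label{reduce}
It suffices to find a generic extension $\bL[A]$ of $\bL$, and a proper ideal $I$ in it, such that the following hold in $\bL[A]$:
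\begin{itemize}
\item $I$ is nonmeager (Lemma \ref{nonmeager});
\item every set of reals in $\bL(\bbR)$ is universally measurable (Lemma \ref{meas});
\item $I$ and its complement are $\Sigma^1_3$ (Lemma \ref{witness}).
\end{itemize}
Indeed, the $\bL(\bbR)$ of this model satisfies $\DC$. Forcing over it with $\Col(\omega_1,\bbR)$ adds no countable sequences of ordinals and gives a model of $\ZFC$, which is a generic extension of $\bL$ by (F1). By homogeneity, every set of reals definable there from a countable sequence of ordinals lies in $\bL(\bbR)$. The filter dual to $I$ then witnesses Theorem \ref{main}.
\end{remark}

\section{Codes and Skolem hulls}\label{codesec}

In this section and the next we work in $\bL$, except that strings and generic filters need not be constructible. The \emph{block} of $\mu$ is the interval $B_\mu=[\mu,\mu^+)$. We write $\ZF^-$ for $\ZF$ with Collection and without Power Set. The \emph{hull} of a subset of $\bL_\chi$ is the set of elements definable in $\bL_\chi$ from its members.

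\begin{lem}\label{inhull}
If $\chi>\kappa$ is regular, $\mu\subseteq N\prec\bL_\chi$ and $\mu\notin N$, then $N\cap\kappa=\mu$.
\end{lem}

\begin{proof}
A successor cardinal is definable from its predecessor, so $\mu$ is a limit cardinal. It is the critical point of the inverse $j$ of the transitive collapse of $N$, so it is regular in that collapse. Thus $j(\mu)$ is inaccessible, and $j(\mu)\geq\kappa$.
\end{proof}

The next lemma lets us write independent information at all cardinals in a coherent way.

\begin{lem}\label{read}
There is a definable operation $\rd$, absolute for transitive models of $\ZF^-$, with the following property. Whenever $\bar t=\langle t_\mu:\mu<\rho\rangle$ and each $t_\mu$ is in $\bL_{\mu^+}$, there is a set $T\subseteq\kappa$ such that $\rd(T\cap\mu,\mu)=t_\mu$ for all $\mu<\rho$.
\end{lem}

\begin{proof}
Using G\"odel pairing, regard $v\subseteq\mu$ as a set of sentences in the language of set theory with a constant $\dot t$ and constants for the ordinals below $\mu$. If $v$ is the theory of a wellfounded extensional structure all of whose elements are definable, let $\rd(v,\mu)$ be the value at $\mu$ of the interpretation of $\dot t$ in the transitive collapse. If this does not make sense, let $\rd(v,\mu)=\emptyset$.

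Let $T$ be the theory of $(\bL_{\kappa^+},\bar t)$ with constants for the ordinals below $\kappa$. Then $T\cap\mu$ is the theory of the hull $N$ of $\mu\cup\{\bar t\}$. For $\mu<\rho$ we have $N\cap\kappa\neq\mu$, so $\mu\in N$ by Lemma \ref{inhull}. Hence $t_\mu\in N$, and the collapse of $N$ fixes both $\mu$ and $t_\mu$.
\end{proof}

\begin{df}\label{apparatus}
We fix the following objects.
\begin{itemize}
\item For $\iota\in B_{\mu^+}$, $b_\iota$ is the $<_{\bL}$-least subset of $\mu^+$ coding a wellorder of type $\iota$.
\item For $\lambda$ a limit cardinal and $\iota\in B_\lambda$, $\eta(\iota)$ is the least $\eta>\iota$ such that $\bL_\eta\models\ZF^-$ and no ordinal in $[\lambda,\iota]$ is regular in $\bL_\eta$. Since $\lambda$ is singular, $\eta(\iota)<\lambda^+$. We let $f_\iota$ be the $<_{\bL}$-least element of $\prod_{\mu<\lambda}B_\mu$ which eventually dominates every element of this product lying in $\bL_{\eta(\iota)}$. It exists because there are only $\lambda$ functions to dominate.
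\item Suppose that there is a largest $\beta>\delta$ such that $\bL_\beta\models\ZF^-+{}$``$\delta$ is a cardinal'', and that in this $\bL_\beta$ the largest cardinal is the $\gamma$th cardinal successor of the least inaccessible. Then $\tg(\delta)=\gamma$. Otherwise $\tg(\delta)=0$.
\item For $v\subseteq\mu$ and $s\in\omega$, $\lab_\mu(v,s)=\mu+\omega\cdot o(v)+s$, where $o(v)$ is the position of $v$ in $<_{\bL}$. Thus $\lab_\mu$ is an injection into $B_\mu$.
\end{itemize}
\end{df}

A \emph{string} is a partial function $u$ on $[\omega_1,\kappa)$ such that each $u(\iota)$ is a constructible subset of $|\iota|$. Suppose that $\gamma\in B_\mu$ and $\iota\in B_{\mu^+}$ are in $\dom(u)$. We say that $\gamma$ \emph{confirms} $\iota$ in $u$ if $\rd(u(\gamma),\mu)$ is a tuple whose first entry is an ordinal $\delta>\gamma$, and whose second entry is a function sending $b_\iota\cap\delta$ to $u(\iota)\cap\delta$.

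\begin{df}\label{codedef}
A \emph{code} is a string $u$ with domain of the form $[\nu,\kappa)$ such that
\begin{enumerate}
\item if $\mu\geq\nu$ and $\iota\in B_{\mu^+}$, then all sufficiently large $\gamma\in B_\mu$ confirm $\iota$;
\item if $\lambda>\nu$ is a limit cardinal and $\iota\in B_\lambda$, then $u(f_\iota(\mu))=u(\iota)\cap\mu$ for all sufficiently large $\mu<\lambda$.
\end{enumerate}
The \emph{seed} of $u$ is $u\rest B_\nu$.

A \emph{closure point} of a string $u'$ is an ordinal $\delta\in B_\mu\setminus\{\mu\}$, for some $\mu$, such that $u'$ maps all of $[\mu,\delta)$ into $\bL_\delta$. A pair of strings $(u,u')$ with $\dom(u')\subseteq\dom(u)$ has \emph{type} $s$ if
\[\tg(\delta)\neq\lab_\mu(u(\mu),s)\]
whenever $\delta\in B_\mu$ is a closure point of $u'$.
\end{df}

Call an ordinal $\beta$ \emph{suitable} if $\bL_\beta$ is a model of $\ZFC$ with no inaccessible cardinal. So $\kappa$ is suitable. The definitions above make sense with any suitable $\beta$ in place of $\kappa$, with cardinals and the objects of Definition \ref{apparatus} computed in $\bL_\beta$, and with values of strings in $\bL_\beta$. We then speak of $\beta$-codes. If $\beta<\beta'$ are suitable and every ordinal below $\delta\leq\beta$ has the same cardinality in $\bL_\beta$ as in $\bL_{\beta'}$, then the two versions of Definition \ref{codedef} agree below $\delta$.

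The clauses defining a code determine $u(\iota)$ from $u\rest\iota$ for all $\iota$ beyond the first block. So a transitive model of $\ZFC$ of height $\beta$ can recover every proper initial segment of a $\beta$-code from its seed, by an absolute recursion. In such a model, ``$v$ and $v'$ are the seeds of a pair of $\beta$-codes of type $s$'' is a first-order statement.

\begin{df}
A pair of strings $(u,u')$ with $\dom(u')\subseteq\dom(u)$ is $s$-\emph{sound} if the following holds. Suppose that $\beta$ is suitable, $\mu<\beta<\mu^+$, $\delta=(\mu^+)^{\bL_\beta}$ and $[\mu,\delta)\subseteq\dom(u')$. Let $v=u\rest[\mu,\delta)$ and $v'=u'\rest[\mu,\delta)$, regarded as sets of pairs of ordinals. If $\bL_\beta[v,v']\models\ZFC$, then $v$ and $v'$ are the seeds of a pair of $\beta$-codes of type $s$.
\end{df}

This definition also relativizes to any suitable ordinal in place of $\kappa$.

\begin{lem}\label{prop}
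Let $\beta\leq\beta'$ be suitable, and let $(u,u')$ be a pair of $\beta'$-codes with the same domain which has type $s$ and is $s$-sound relative to $\beta'$. If a transitive model $N\models\ZFC$ of height $\beta$ contains the seeds of $u$ and $u'$, then these are also the seeds of a pair of $\beta$-codes of type $s$.
\end{lem}

\begin{proof}
If $\beta=\beta'$ or $\beta$ is a cardinal of $\bL_{\beta'}$, restrict $u$ and $u'$ to $\beta$. Otherwise let $\mu$ be the cardinality of $\beta$ in $\bL_{\beta'}$, and let $\delta=(\mu^+)^{\bL_\beta}$. The two decoding procedures agree below $\delta$, so $u\rest\delta$ and $u'\rest\delta$ are in $N$. By soundness, their restrictions to $[\mu,\delta)$ are the seeds of a pair of $\beta$-codes of type $s$. Join these to $u\rest\mu$ and $u'\rest\mu$.
\end{proof}

We now describe the hulls which will guide our constructions. Fix $\theta$ and an ordinal $\gamma\in[\omega,\theta^+)$. Let $\chi=\kappa^{+\gamma+1}$, and fix $x\in\bL_\chi$. Let $\langle\chi_\zeta:\zeta\leq\theta\rangle$ list the first $\theta+1$ ordinals $\eta$ with $x\in\bL_\eta\prec\bL_\chi$. For $\xi\leq\theta$ and $\mu\geq\theta$, let
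\begin{itemize}
\item $N^\mu_\xi$ be the hull in $\bL_\chi$ of $\mu\cup\{x\}\cup\{\chi_\zeta:\zeta<\xi\}$;
\item $\delta^\mu_\xi$ be the least ordinal not in $N^\mu_\xi$;
\item $\rho_\xi$ be the least $\rho\geq\theta$ with $N^\rho_\xi\cap\kappa=\rho$.
\end{itemize}
Each $\rho_\xi$ is a limit cardinal. If $\theta\leq\mu<\rho_\xi$ then $\mu\in N^\mu_\xi$ by Lemma \ref{inhull}. In that case $\delta^\mu_\xi=N^\mu_\xi\cap\mu^+$ and $\bL_{\delta^\mu_\xi}\prec\bL_{\mu^+}$.

\begin{lem}\label{hull}
Suppose that $\xi$ is $0$ or a limit ordinal.
\begin{enumerate}
\item If $\theta\leq\mu<\rho_\xi$, then the transitive collapse of $N^\mu_\xi$ is the tallest level of $\bL$ satisfying $\ZF^-+{}$``$\delta^\mu_\xi$ is a cardinal'', and $\tg(\delta^\mu_\xi)=\gamma$.
\item Let $\lambda\in(\theta,\rho_\xi]$ be a limit cardinal and let $\iota\in B_\lambda$. Then for all sufficiently large $\mu<\lambda$, $f_\iota(\mu)<\delta^\mu_\xi$ if and only if $\iota<\delta^\lambda_\xi$.
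\end{enumerate}
\end{lem}

\begin{proof}
Fix $\mu\geq\theta$, and let $j\colon\bL_\beta\to\bL_\chi$ invert the collapse of $N^\mu_\xi$. Write $\bar x$ and $\bar\chi_\zeta$ for the preimages of $x$ and $\chi_\zeta$, and let $X=\{\bar x\}\cup\{\bar\chi_\zeta:\zeta<\xi\}$.

Suppose that $\xi$ is a limit. Since $N^\mu_\zeta\subseteq\bL_{\chi_\zeta}$ for each $\zeta$, the models $\bL_{\bar\chi_\zeta}$ form an elementary chain with union $\bL_\beta$. Conversely, if $\alpha<\beta$ and $\bar x\in\bL_\alpha\prec\bL_\beta$, then $x\in\bL_{j(\alpha)}\prec\bL_{\chi_\zeta}$ for some $\zeta<\xi$, so $\alpha$ is one of the $\bar\chi_{\zeta'}$. Thus the $\bar\chi_\zeta$ are exactly the ordinals $\alpha<\beta$ with $\bar x\in\bL_\alpha\prec\bL_\beta$.

So whether $\xi$ is $0$ or a limit, $X$ belongs to every $\bL_\eta\models\ZF^-$ with $\eta>\beta$. Such an $\bL_\eta$ can compute the hulls in $\bL_\beta$ of the sets $\nu\cup X$ for $\nu\leq\mu$. It therefore sees that $|\bL_\beta|=\mu$, and it contains $\langle\delta^\nu_\xi:\theta\leq\nu<\mu\rangle$.

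This gives the first statement of (1), since $\delta^\mu_\xi=(\mu^+)^{\bL_\beta}$. The ordinal $\gamma<\mu^+$ is definable in $\bL_\chi$, so it is fixed by $j$, and the second statement follows.

For (2), suppose first that $\iota<\delta^\lambda_\xi$. Then for all large $\mu<\lambda$ both $f_\iota$ and $\mu$ are in $N^\mu_\xi$, so $f_\iota(\mu)<\delta^\mu_\xi$. Now suppose that $\iota\geq\delta^\lambda_\xi$, and let $\bL_\beta$ be the collapse of $N^\lambda_\xi$. Being a critical point, $\delta^\lambda_\xi$ is regular in $\bL_\beta$, so $\eta(\iota)>\beta$. Hence $f_\iota$ eventually dominates $\langle\delta^\mu_\xi:\theta\leq\mu<\lambda\rangle$.
\end{proof}

\section{Adding codes generically}\label{forcesec}

A \emph{frame} is a function $\sigma\in\bL$ from a subset of $\kappa\times\omega$ to the successor cardinals below $\kappa$, such that $\sigma(i,s)=\sigma(i,0)>i$ whenever $(i,s)\in\dom(\sigma)$. We will add one code for each $c\in\dom(\sigma)$, starting at $\sigma(c)$.

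\begin{df}\label{podef}
A condition in $\bbP(\sigma)$ is a sequence $p=\langle(u_c,r_c):c\in\dom(\sigma)\rangle$ in $\bL$ with the following properties.
\begin{enumerate}
\item Each $u_c$ is a string whose domain is contained in $[\sigma(c),\kappa)$ and meets each block in a proper initial segment. The union of these domains is bounded in $\kappa$.
\item\label{limcl} Let $\lambda>\sigma(c)$ be a limit cardinal and let $\iota\in B_\lambda$. If $\iota\in\dom(u_c)$, then $u_c(f_\iota(\mu))$ is defined and equal to $u_c(\iota)\cap\mu$ for all large $\mu<\lambda$. If $\iota\notin\dom(u_c)$, then $f_\iota(\mu)\notin\dom(u_c)$ for all large $\mu<\lambda$.
\item $r_c\subseteq\dom(u_c)\cap\bigcup_{\mu\geq\sigma(c)}B_{\mu^+}$, and $|r_c\cap B_{\mu^+}|\leq\mu$ for all $\mu$.
\item\label{paircl} If $(i,s)\in\dom(\sigma)$ and $s>0$, then $\dom(u_{i,s})\subseteq\dom(u_{i,0})$, and the pair $(u_{i,0},u_{i,s})$ has type $s$ and is $s$-sound.
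\end{enumerate}
We let $q\leq p$ if, for each $c$, we have $u^q_c\supseteq u^p_c$ and $r^q_c\supseteq r^p_c$, and every element of $B_\mu\cap\dom(u^q_c)\setminus\dom(u^p_c)$ confirms every element of $r^p_c\cap B_{\mu^+}$ in $u^q_c$.
\end{df}

Splitting the set of first coordinates $i$ in two factors $\bbP(\sigma)$ as a product. Deleting a coordinate $c=(i,s)$ with $s>0$ is a projection onto the forcing for the smaller frame, because extending $u_{i,0}$ does not affect clause (\ref{paircl}) for $c$. If $K\subseteq\bbP(\sigma)$ is generic, we write $K\setminus c$ for its image under this projection.

\begin{lem}\label{ext}
Let $p\in\bbP(\sigma)$, and let $e\subseteq\kappa$ be bounded in $\kappa$ and in each block. Then there is a $q\leq p$ with $e\setminus\sigma(c)\subseteq\dom(u^q_c)$ for all $c$. Moreover, $u^q_c(\iota)\neq u^q_{c'}(\iota)$ whenever $c\neq c'$ and $\iota$ has been added to both domains.
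\end{lem}

\begin{proof}
Form the hulls of Section \ref{codesec} with $\theta=\omega_1$, $\gamma=\omega$, $x=(\sigma,p,e)$ and $\xi=0$, and omit the subscript $0$. Then $e$ and all the domains in $p$ are contained in $\rho$.

Suppose that $\sigma(c)\leq\mu<\rho$. Then $c,\mu\in N^\mu$. So $e\cap B_\mu$ and $\dom(u_c)\cap B_\mu$ are bounded in $\delta^\mu$, and the sets $b_\iota\cap\delta^\mu$ for $\iota\in r_c\cap B_{\mu^+}$ are distinct. Let $D_{c,\mu}$ send each such $b_\iota\cap\delta^\mu$ to $u_c(\iota)\cap\delta^\mu$. Choose $\eta_\mu<\mu^+$ such that $\bL_{\eta_\mu}$ contains a map from $\mu$ onto $\delta^\mu$. By Lemma \ref{read} there is a set $T_c$ with
\[\rd(T_c\cap\mu,\mu)=(\delta^\mu,D_{c,\mu},\eta_\mu,c)\qquad(\sigma(c)\leq\mu<\rho).\]
For each such $\mu$, extend $u_c$ to $[\mu,\delta^\mu)$ by giving every new point the value $T_c\cap\mu$. Leave $r_c$ unchanged, and call the result $q$.

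Clause (\ref{limcl}) for $q$ follows from the same clause for $p$ and Lemma \ref{hull}(2). In particular, if $\iota\in B_\lambda$ is a new point, then so is $f_\iota(\mu)$ for all large $\mu$.

For clause (\ref{paircl}), note that $T_c\cap\mu\notin\bL_{\delta^\mu}$, since $\rd$ recovers $\delta^\mu$ from it. So there are no new closure points. A model of $\ZFC$ of height $\beta$ containing $T_c\cap\mu$ contains $\eta_\mu$, and so $(\mu^+)^{\bL_\beta}>\delta^\mu$. Thus the new instances of soundness are vacuous. The choice of $D_{c,\mu}$ gives $q\leq p$, and the last entry of the tuple gives the final statement of the lemma.
\end{proof}

The sets $r_c$ can be enlarged freely within the limits of Definition \ref{podef}. It follows that a generic $K$ yields codes $u^K_c=\bigcup_{p\in K}u^p_c$, and that each pair $(u^K_{i,0},u^K_{i,s})$ with $s>0$ has type $s$ and is $s$-sound.

\begin{lem}\label{closure}
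Suppose that all values of $\sigma$ are at least $\theta$, that $p_0\in\bbP(\sigma)$, and that $F(\zeta,p)\leq p$ for all $\zeta<\theta$ and $p\in\bbP(\sigma)$. Let $\gamma\in[\omega,\theta^+)$ be different from $\lab_\theta(u^q_{i,0}(\theta),s)$ for all $q\leq p_0$ and all $(i,s)\in\dom(\sigma)$ with $s>0$. Then there is a descending sequence $\langle p_\xi:\xi\leq\theta\rangle$ with $p_{\zeta+1}\leq F(\zeta,p_\zeta)$ for all $\zeta<\theta$, such that for each limit $\xi$,
\begin{itemize}
\item $p_\xi$ is the coordinatewise union of the earlier conditions, and
\item if $\sigma(c)=\theta$, then $\sup(\dom(u^{p_\xi}_c)\cap B_\theta)$ has tag $\gamma$.
\end{itemize}
\end{lem}

\begin{proof}
Form the hulls for $\theta$, $\gamma$ and $x=(\theta,\sigma,p_0,F)$. Let $p_{\zeta+1}$ be the $<_{\bL}$-least $q\leq F(\zeta,p_\zeta)$ such that
\begin{equation}\label{fill}
[\mu,\delta^\mu_\zeta)\subseteq\dom(u^q_c)\quad\text{and}\quad N^\mu_\zeta\cap B_{\mu^+}\subseteq r^q_c\qquad\text{whenever }\sigma(c)\leq\mu<\rho_\zeta.
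\end{equation}
Such a $q$ exists by Lemma \ref{ext}. Take unions at limits. The construction through stage $\zeta+1$ is definable in $\bL_\chi$ from $x$ and $\chi_\zeta$, so $p_{\zeta+1}$ and $\rho_\zeta$ are in $N^\theta_{\zeta+1}$.

Let $\xi$ be a limit. We must show that $p_\xi$ is a condition, as it then extends the earlier ones. We have $\rho_\xi=\sup_{\zeta<\xi}\rho_\zeta$. By (\ref{fill}) and the fact that each $p_{\zeta+1}$ is in $N^\theta_\xi$,
\[\dom(u^{p_\xi}_c)=\bigcup\{[\mu,\delta^\mu_\xi):\sigma(c)\leq\mu<\rho_\xi\}.\]
The size requirement on $r_c$ holds because $\xi\leq\theta$. The first half of clause (\ref{limcl}) is inherited from the earlier conditions, and the second half follows from Lemma \ref{hull}(2). The only possible new closure points are the ordinals $\delta^\mu_\xi$. These have tag $\gamma$ by Lemma \ref{hull}(1), so the hypothesis on $\gamma$ shows that types are preserved.

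It remains to check soundness. A new instance is given by a pair $(i,s)$, a cardinal $\mu\in[\sigma(i,s),\rho_\xi)$ and a suitable $\beta$ with $(\mu^+)^{\bL_\beta}=\delta^\mu_\xi$. Let $j$ invert the collapse of $N^\mu_\xi$, and let $\bar\kappa=j^{-1}(\kappa)$, a suitable ordinal. By Lemma \ref{hull}(1), $\beta$ is at most the height of the collapse. Since $\bL_\beta$ has no inaccessible, $\beta\leq\bar\kappa$. For $c\in\{(i,0),(i,s)\}$ let
\[\bar u_c=\bigcup_{\zeta<\xi}j^{-1}\bigl(u^{p_{\zeta+1}}_c\rest[\mu,\kappa)\bigr).\]
This agrees with $u^{p_\xi}_c$ on $[\mu,\delta^\mu_\xi)$.

Each $\iota\in N^\mu_\xi\cap[\mu,\kappa)$ lies in some $N^\mu_\zeta$ with $\zeta<\xi$ and $\mu<\rho_\zeta$, and then $\iota<\rho_\zeta$. By (\ref{fill}), $\iota\in\dom(u^{p_{\zeta+1}}_c)$. If $|\iota|$ is a successor cardinal above $\mu$, then also $\iota\in r^{p_{\zeta+1}}_c$. By the elementarity of $j$, applied to the conditions and to the order relations between them, $\bar u_c$ is a $\bar\kappa$-code.

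Each instance of the type and soundness requirements relative to $\bar\kappa$ involves a bounded part of one block, and so is covered by a single $j^{-1}(p_{\zeta+1})$. Thus $(\bar u_{i,0},\bar u_{i,s})$ has type $s$ and is $s$-sound relative to $\bar\kappa$. Lemma \ref{prop}, with $\beta'=\bar\kappa$, now gives the required instance.
\end{proof}

Taking $\gamma=\omega$, we see that $\bbP(\sigma)$ adds no $\theta$-sequences of ordinals if all values of $\sigma$ are at least $\theta$.

For an arbitrary frame, let $\sigma^\theta(c)=\max(\sigma(c),\theta)$. For $p\in\bbP(\sigma)$, let $p^\theta\in\bbP(\sigma^\theta)$ be obtained by restricting each $u_c$ to $[\theta,\kappa)$ and each $r_c$ to $[\theta^+,\kappa)$. This map is a projection, since any $q\leq p^\theta$ can be joined to the rest of $p$. We write $K^\theta$ for the image of a generic $K$.

\begin{lem}\label{factor}
Let $K\subseteq\bbP(\sigma)$ be $\bL$-generic. In $\bL[K^\theta]$, the quotient $\{p:p^\theta\in K^\theta\}$ is a union of $\theta$ linked sets, and it is equivalent to a partial order of size at most $\theta^+$. If $Q\in\bL$ has size at most $\theta$ and $h\subseteq Q$ is $\bL[K]$-generic, then
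\begin{enumerate}
\item in $\bL[K][h]$, $\theta^+$ is regular, $2^\theta=\theta^+$ and $\kappa$ is inaccessible;
\item every subset of $\theta$ in $\bL[K][h]$ lies in $\bL[K'][h]$, where $K'$ is the restriction of $K$ to the coordinates $c$ with $\sigma(c)<\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
Fewer than $\theta$ coordinates have $\sigma(c)<\theta$. Two conditions in the quotient with the same strings below $\theta$ are compatible, and there are at most $\theta$ possibilities for these strings. If the conditions also have the same sets $r_c\cap\theta^+$, then they are compatible with the same members of the quotient. This proves the first statement.

So $\bL[K][h]$ is a $\theta^+$-c.c.\ extension of $\bL[K^\theta]$, which has no new $\theta$-sequences of ordinals. Hence every $\theta$-sequence of ordinals in $\bL[K][h]$ is covered by a constructible set of size $\theta$. Also, every subset of $\theta$ has a nice name which lies in $\bL$ and mentions only $Q$ and the coordinates with $\sigma(c)<\theta$. This gives (2). Counting names, and then letting $\theta$ increase, gives (1).
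\end{proof}

\begin{lem}\label{stat}
Let $\sigma$ be a nonempty frame with all values at most $\theta$, and let $K\subseteq\bbP(\sigma)$ be $\bL$-generic. Suppose that $\gamma\in B_\theta$ is different from $\lab_\theta(u^K_{i,0}(\theta),s)$ for all $(i,s)\in\dom(\sigma)$ with $s>0$. Then
\[S_\gamma=\{\delta\in B_\theta:\tg(\delta)=\gamma\}\]
is stationary in $\theta^+$ in $\bL[K]$.
\end{lem}

\begin{proof}
By the chain condition in Lemma \ref{factor}, we may assume that $\sigma$ is constantly $\theta$. Suppose that $p_0\in K$ decides all the values $u^K_{i,0}(\theta)$ and forces that $\dot C$ is a club disjoint from $S_\gamma$. Fix a coordinate $c$, and let $\ell(p)=\sup(\dom(u^p_c)\cap B_\theta)$. Let $F(\zeta,p)$ be a condition $q\leq p$ forcing some ordinal in $(\ell(p),\ell(q))$ into $\dot C$. The condition $p_\omega$ from Lemma \ref{closure} forces $\ell(p_\omega)\in\dot C\cap S_\gamma$, a contradiction.
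\end{proof}

\section{Extending the ideal}\label{idealsec}

A set $t\subseteq\omega$ is \emph{sparse over} a model $N$ if, for each sequence $\langle e_n:n\in\omega\rangle\in N$ of pairwise disjoint nonempty finite subsets of $\omega$, $t$ misses infinitely many $e_n$. Subsets of sparse sets are sparse, and a sparse set which belongs to $N$ is finite.

\begin{lem}\label{sparse}
Let $t$ be sparse over $N$, and let $N'$ be a generic extension of $N$.
\begin{enumerate}
\item If $t\in N'$ and $t'$ is sparse over $N'$, then $t\cup t'$ is sparse over $N$.
\item If $t\in N[H]$, where $H$ is $N'$-generic for a partial order in $N$, then $t$ is sparse over $N'$.
\item If $N'$ is an $\omega^\omega$-bounding extension of $N$, then $t$ is sparse over $N'$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply the sparseness of $t'$ to the subsequence of the $e_n$ missed by $t$.

For (2), let $\dot t\in N$ be a name for $t$. Suppose that $p\in H$ forces over $N'$ that $\dot t$ meets every member of some sequence as above. Then there are finite sets $e$ with arbitrarily large minimum such that $p$ forces $\dot t\cap e\neq\emptyset$. This statement is absolute to $N$, so $N$ contains a disjoint sequence of such sets. This contradicts the sparseness of $t$ over $N$.

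For (3), given $\langle e_n:n\in\omega\rangle\in N'$, there is in $N$ a partition of $\omega$ into finite intervals each of which contains some $e_n$.
\end{proof}

A \emph{basic forcing} is a product $\bbP(\sigma)\times Q$, where $Q\in\bL_\kappa$ and $\dom(\sigma)=J\times\omega$ for a bounded $J\subseteq\kappa$. We write its generic filters as $U=(K,h)$. After reindexing, a product of two basic forcings is basic. For $\theta=\nu^+$, let $\bbP_\theta$ be $\bbP(\sigma)$ for the frame with domain $B_\nu\times\omega$ and constant value $\theta$, and let
\[\bbU_\theta=\bbP_\theta\times\Col(\omega,\theta^+).\]

Suppose that $\bm=(M,I)$, where $M$ is a model and $I$ is an ideal on $\omega$ in $M$, and let $a$ be a bounded subset of $\kappa$. We let $\bm[a]$ consist of $M[a]$ and the ideal generated there by $I$ and the sets $\{n:\omega\cdot\xi+2n\in a\}$ for $\xi<\kappa$. Thus a set of odd ordinals enlarges the model without adding generators.

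Let $\bm_0=(\bL,[\omega]^{<\omega})$. A \emph{state} is a pair $\bm_0[a]$ such that $a$ lies in an extension of $\bL$ by a basic forcing. By (F3), any basic extension of the model of a state is contained in a basic extension of $\bL$. So $\kappa$ is inaccessible in it.

A state $(M',I')$ is \emph{conservative} over $(M,I)$ if $M\subseteq M'$, $I\subseteq I'$, and for each $y'\in I'$ there is a $y\in I$ such that $y'\setminus y$ is sparse over $M$. This implies that $I'\cap M=I$. By Lemma \ref{sparse}(1), conservativity is transitive.

For $z\in2^\omega$ and $k\in 2$, the corresponding \emph{pattern} is
\[\Pi(z,k)=\{1+k\}\cup\{3+2n+z(n):n\in\omega\}.\]
No pattern is contained in another. For a state $\bm=(M,I)$ and a real $z\in M$, we let $\Pi_{\bm}(z)$ be $\Pi(z,1)$ if $z\in I$, and $\Pi(z,0)$ otherwise. This does not change in conservative extensions.

\begin{df}\label{permit}
Let $\bm=(M,I)$ be a state, and let $U=(K,h)$ be $M$-generic for a basic forcing with index set $J$. A bounded set $a\subseteq\kappa$ in $M[U]$ is \emph{permitted} for $(\bm,U)$ if
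\begin{enumerate}
\item $\bm[a]$ is conservative over $\bm$, and
\item\label{local} for each $i\in J$ there is a real $z\in M[a]$ such that $a$ is small over $M[K\setminus(i,s)]$ for every positive $s\notin\Pi_{\bm[a]}(z)$.
\end{enumerate}
We write $\bm\preceq\bm'$ if $\bm'=\bm[a]$ for some $a$ which is permitted for $(\bm,U)$ for some $U$.
\end{df}

Clause (\ref{local}) says that, up to small forcing, $a$ uses only codes which record a true statement. Whether $a$ is permitted for $(\bm,U)$ depends only on $\bm[a]$.

\begin{lem}\label{amalg}
Let $U_1\times U_2$ be $M$-generic for a product of basic forcings, and let $a_1$ be permitted for $(\bm,U_1)$.
\begin{enumerate}
\item If $a_2$ is permitted for $(\bm[a_1],U_2)$, then $\bm\preceq\bm[a_1][a_2]$.
\item If $a_2$ is permitted for $(\bm,U_2)$, then it is permitted for $(\bm[a_1],U_2)$.
\end{enumerate}
In particular, by (1) and (F3), the relation $\preceq$ is transitive.
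\end{lem}

\begin{proof}
For (1) we use the filter $U_1\times U_2$. Conservativity is transitive, so it suffices to check clause (\ref{local}), with the reals $z$ already given.

Suppose that $c$ is a coordinate of $K_1$ and $a_1$ is small over $M[K_1\setminus c]$. By (F2), $a_1$ is small over $M[U_2][K_1\setminus c]$, and $a_2\in M[U_2][a_1]$. Suppose instead that $c$ is a coordinate of $K_2$ and $a_2$ is small over $M[a_1][K_2\setminus c]$. By (F2), $a_2$ is small over $M[U_1][K_2\setminus c]$. In both cases $a_1$ and $a_2$ lie in a small extension of $M[(K_1\times K_2)\setminus c]$.

For (2), Lemma \ref{sparse}(2) shows that $\bm[a_1][a_2]$ is conservative over both $\bm[a_1]$ and $\bm[a_2]$. In particular, the reals of $M[a_2]$ keep their patterns. Clause (\ref{local}) then follows from (F2).
\end{proof}

\begin{lem}\label{absorb}
Let $\bbU$ be a basic forcing. For all sufficiently large $\theta$ there is in $\bL$ a complete embedding of $\bbU$ into the completion of $\bbU_\theta$ with the following property. If $\bm=(M,I)$ is a state, $U'\subseteq\bbU_\theta$ is $M$-generic and $U\subseteq\bbU$ is the induced filter, then every set permitted for $(\bm,U)$ is permitted for $(\bm,U')$.
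\end{lem}

\begin{proof}
Let $\bbU=\bbP(\sigma)\times Q$, and take $\theta>\omega_1$ above $|Q|$ and all values of $\sigma$. After reindexing, $\bbP(\sigma^\theta)$ is a factor of $\bbP_\theta$. By Lemma \ref{factor} and (F4), $\bbU$ embeds completely in the completion of $\bbP(\sigma^\theta)\times\Col(\omega,\theta^+)$, by an embedding which fixes $\bbP(\sigma^\theta)$. So we can write $U'=(K^\theta\times K'',h')$, where $U=(K,h)\in M[K^\theta][h']$.

If $a\in M[U]$ is small over $M[K\setminus c]$, then it is small over $M[K^\theta\setminus c]$ by Lemma \ref{factor}. By (F2) it is then small over $M[K''][K^\theta\setminus c]$. For the coordinates of $K''$, clause (\ref{local}) holds with any $z$, since $a\in M[K^\theta][h']$.
\end{proof}

The next lemma allows a random real to be moved to the start of a construction, however it is related to the codes added during that construction.

\begin{lem}\label{random}
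Suppose that $\bm=(M,I)\preceq\bm[a]$, and that $g\in M[a]$ is $M$-generic for a small $\omega^\omega$-bounding partial order. Let $\bm^g$ be the state consisting of $M[g]$ and the ideal generated there by $I$. Then $\bm^g\preceq\bm[a]$.
\end{lem}

\begin{proof}
By Lemma \ref{absorb} we may assume that $a$ is permitted for $(\bm,U)$, where $U=(K,h)$ is generic for $\bbU_\theta$ and $\theta$ is as large as we like.

The model $M$ is contained in a basic extension $\bL[U_0]$, and by (F3) we may take $U_0\times K$ to be $\bL$-generic. For large $\theta$, Lemma \ref{factor}(2) shows that each subset of $\theta$ in $M[K]$ lies in $\bL[U_0]$, and hence in $M$ by (F2). Taking $\theta$ above the size of the forcing for $g$, we get that $g$ is $M[K]$-generic. So $K$ is $M[g]$-generic. By (F1) and (F4), there is an $h'\subseteq\Col(\omega,\theta^+)$ generic over $M[g][K]$ with $M[U]\subseteq M[g][K][h']$.

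We claim that $a$ is permitted for $(\bm^g,(K,h'))$. The state $\bm^g[a]=\bm[a]$ is conservative over $\bm^g$ by Lemma \ref{sparse}(3). If $a$ is small over $M[K\setminus c]$, then by (F1) it is small over the intermediate model $M[g][K\setminus c]$.
\end{proof}

\section{Measure and category}\label{modelsec}

Call the successor cardinals $\theta\in(\omega_1,\kappa)$ \emph{stages}. We define a forcing $\bbW\in\bL$ which, for each stage $\theta$, adds a generic filter $U_\theta=(K_\theta,h_\theta)$ for $\bbU_\theta$ and chooses an ordinal $\xi_\theta<\nu_\theta$. The product of the $\bbP_\theta$ is taken with bounded support, so it is $\bbP(\sigma)$ for a single frame. The product of the collapses and of the atomic forcings choosing the $\xi_\theta$ is taken with finite support. The cardinals $\nu_\theta<\kappa$ are chosen recursively, using Lemma \ref{factor}, so that $\bbW_{<\theta}\times\bbU_\theta$ forces $\nu_\theta$ to be a cardinal greater than $2^\theta$. Here and below, a subscript denotes restriction to a set of stages. The restriction of $\bbW$ to a bounded interval of stages is basic.

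Let $G\subseteq\bbW$ be $\bL$-generic. We recursively define sets $a_\theta\subseteq\theta$, and let
\[A=\{\theta+\zeta:\theta\text{ is a stage and }\zeta\in a_\theta\},\qquad \bm_\mu=(M_\mu,I_\mu)=\bm_0[A\cap\mu].\]
At stage $\theta$, consider the $\xi_\theta$th subset of $\theta$ in the canonical wellorder of $\bL[A\cap\theta,U_\theta]$. If it exists and is permitted for $(\bm_\theta,U_\theta)$, let it be $a_\theta$. Otherwise let $a_\theta=\emptyset$, which is always permitted. Thus $\bm_{\theta^+}=\bm_\theta[a_\theta]$.

Our model is $\bL[A]$, and our ideal is $I=\bigcup_\mu I_\mu$.

\begin{lem}\label{chain}
If $\mu<\nu$, then $A\cap\nu$ is permitted for $(\bm_\mu,G_{[\mu,\nu)})$. Every real in $\bL[A]$ belongs to some $M_\mu$, and $\kappa$ is regular in $\bL[A]$.
\end{lem}

\begin{proof}
The recursion defining $A\cap\nu$ can be carried out in $M_\mu[G_{[\mu,\nu)}]$. Conservativity follows by induction on $\nu$, since at a limit cardinal each member of $I_\nu$ is contained in a member of an earlier ideal.

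For clause (\ref{local}), let $i$ be an index from stage $\theta$, and use the real $z$ given for $i$ by the fact that $a_\theta$ is permitted. Suppose that $a_\theta$ is small over $M_\theta[K_\theta\setminus c]$. Write $G_{[\mu,\nu)}=(K,h)$, and let $N$ be the extension of $M_\mu$ by all of $G_{[\mu,\nu)}$ except $U_\theta$. By (F2), $a_\theta$ is small over $N[K_\theta\setminus c]$, which is a small extension of $M_\mu[K\setminus c]$. The later stages depend on $U_\theta$ only through $a_\theta$, so $A\cap\nu\in N[a_\theta]$. Thus $A\cap\nu$ is small over $M_\mu[K\setminus c]$.

By Lemma \ref{factor}, the product of the $\bbP_\theta$ preserves the inaccessibility of $\kappa$, and the finite support part of $\bbW$ is then $\kappa$-c.c. So $\kappa$ is regular in $\bL[G]$, and by Lemma \ref{factor}(2) each real of $\bL[G]$ is in some $\bL[G_{<\mu}]$. If the real is in $\bL[A]$, then it is also in $M_\mu[G_{\geq\mu}]$, and so it is in $M_\mu$ by (F2).
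\end{proof}

It follows that $I$ is a proper ideal in $\bL[A]$, and that $I\cap M_\mu=I_\mu$ for each $\mu$. Call a state $\bm$ \emph{good} if $\bm\preceq\bm_\mu$ for some $\mu$, and hence for all larger $\mu$. Each $\bm_\mu$ is good.

A \emph{step} for a state $\bm$ with model $M$ is a triple $(\bbU,p,\dot a)\in M$ such that
\begin{itemize}
\item $\bbU$ is a basic forcing and $p\in\bbU$;
\item $\dot a$ is a nice $\bbU$-name for a subset of some ordinal below $\kappa$;
\item $p$ forces that $\dot a$ is permitted for $(\bm,\dot U)$.
\end{itemize}
The \emph{algebra} of the step is the complete algebra generated, below $p$, by the Boolean values of the statements $\xi\in\dot a$. By (F1), $\bm\preceq\bm'$ if and only if $\bm'=\bm[a]$, where $a$ is given by an $M$-generic filter for the algebra of some step.

\begin{lem}\label{saturate}
Let $\bm$ be good, with model $M$, and let $b$ be a nonzero element of the algebra of a step $(\bbU,p,\dot a)$ for $\bm$. Then some $M$-generic filter for this algebra contains $b$ and gives a set $a$ such that $\bm[a]$ is good.
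\end{lem}

\begin{proof}
Fix $\mu$ with $\bm\preceq\bm_\mu$, and fix $p'\leq p$ below $b$. For each large stage $\theta$, let $U^\theta\subseteq\bbU$ be induced from $U_\theta$ by the $<_{\bL}$-least embedding as in Lemma \ref{absorb}.

We argue by density over $\bL[G_{<\mu}]$. Given a condition in $\bbW_{\geq\mu}$, take a large stage $\theta$ beyond its support. Extend the condition on $\bbU_\theta$ to force $p'\in U^\theta$. Next, extend it on $\bbW_{[\mu,\theta)}\times\bbU_\theta$ to decide the position of $\dot a_{U^\theta}$ among the subsets of $\theta$ in $\bL[A\cap\theta,U_\theta]$. Finally, set $\xi_\theta$ equal to this position.

So there is a stage $\theta\geq\mu$ such that $p'\in U^\theta$ and $\xi_\theta$ selects $a=\dot a_{U^\theta}$. By Lemma \ref{absorb}, $a$ is permitted for $(\bm,U_\theta)$. We have $\bm_\theta=\bm[a']$, where $a'$ is permitted for some $(\bm,U')$. By (F3) we may take $U'\times U_\theta$ to be $M$-generic. By Lemma \ref{amalg}(2), $a$ is permitted for $(\bm_\theta,U_\theta)$, so $a_\theta=a$. The same lemma with the two factors exchanged gives $\bm[a]\preceq\bm[a][a']=\bm_{\theta^+}$.
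\end{proof}

Applying this to collapses, coded by sets of odd ordinals, shows that $\kappa=\omega_1$ in $\bL[A]$.

\begin{lem}\label{nonmeager}
The ideal $I$ is nonmeager in $\bL[A]$.
\end{lem}

\begin{proof}
Take a partition of $\omega$ into finite intervals $E_n$ $(n\in\omega)$. It lies in some $M_\mu$. If $C\subseteq\omega$ is Cohen generic over $M_\mu$, then $t=\bigcup_{n\in C}E_n$ is sparse over $M_\mu$. So $\{2m:m\in t\}$ is permitted, for the basic forcing with $J=\emptyset$ and $Q$ Cohen forcing. By Lemma \ref{saturate}, some such $t$ is in $I$. Now apply Theorem \ref{tal}.
\end{proof}

From here on, $\bbR$ denotes the set of reals of $\bL[A]$.

\begin{lem}\label{homog}
For each formula $\varphi$ there is a formula $\varphi^*$ such that, for every good state $(M,I')$ and every finite tuple $\bar y$ of reals and ordinals from $M$,
\[\bL(\bbR)\models\varphi(\bar y)\quad\Longleftrightarrow\quad M\models\varphi^*(\bar y,I').\]
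\end{lem}

\begin{proof}
In $M$, define a finite support iteration $\langle\bbS_n:n\in\omega\rangle$, with limit $\bbS$, together with names for states. The initial state is $(M,I')$. The $n$th iterand is the lottery sum of the algebras of all steps for the $n$th state $\bm$. If it adds the set $a$, then the next state is $\bm[a]$. Let $\dot R$ name the union of the sets of reals of these states. This definition is uniform in $M$ and $I'$.

We claim that each $p\in\bbS$ belongs to an $M$-generic filter $H$ with $\dot R_H=\bbR$. Work in an outer model in which $\bbR$ and $\mathcal P(\bbS)^M$ are countable. We build coherent $M$-generic filters $H_n\subseteq\bbS_n$ whose associated states are good, meeting the following requirements in turn.

Given $H_n$ and a dense set $D\subseteq\bbS$ in $M$, choose $q\in D$ with $q\rest n\in H_n$. Finitely many applications of Lemma \ref{saturate} extend $H_n$ to some $H_m$ containing $q$. At the start we put $p$ into the filter in the same way.

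Given $H_n$ and $y\in\bbR$, choose $\mu$ such that $y\in M_\mu$ and the current state is $\preceq\bm_\mu$. Then $\bm_\mu$ is obtained from the current state by a step, and we let it be the next state.

The filter $H=\bigcup_nH_n$ proves the claim. It follows that we can let $\varphi^*(\bar y,I')$ say that $\bbS$ forces $\bL(\dot R)\models\varphi(\bar y)$.
\end{proof}

\begin{lem}\label{meas}
In $\bL[A]$, every set of reals in $\bL(\bbR)$ is universally measurable.
\end{lem}

\begin{proof}
Let $Z=\{z:\bL(\bbR)\models\varphi(z,\bar y)\}$, where $\bar y$ consists of reals and ordinals, and let $m$ be a Borel probability measure. Choose $\mu$ so that $M_\mu$ contains $\bar y$ and a code for $m$. Since $M_\mu$ has only countably many reals, $m$-almost every real is $m$-random over $M_\mu$.

Let $z$ be such a real. The measure algebra is small and $\omega^\omega$-bounding, so $\bm_\mu^z$ is good by Lemmas \ref{chain} and \ref{random}. By Lemma \ref{homog}, $z\in Z$ if and only if $M_\mu[z]$ satisfies a fixed statement about $z$, $\bar y$ and $I_\mu$. A Borel set representing the Boolean value of this statement agrees with $Z$ on the $m$-random reals over $M_\mu$.
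\end{proof}

\section{Defining the ideal}\label{defsec}

Let $\psi(x,s)$ be the formula saying that the real $x$ codes a hereditarily countable function $v$ such that $v(0)$ and $v(s)$ are the seeds of a pair of codes of type $s$ with the same domain. When $\psi$ is evaluated in a model of suitable height $\beta$, the codes in question are $\beta$-codes.

Say that $x$ is a \emph{witness} for $(z,k)$ if $\bL_\beta[x]\models\psi(x,s)$ whenever $s\in\Pi(z,k)$, $\beta$ is a countable suitable ordinal and $\bL_\beta[x]\models\ZFC$. This relation is $\Pi_1$ over the hereditarily countable sets, without parameters, so it is $\Pi^1_2$. By Remark \ref{reduce}, the following lemma completes the proof of Theorem \ref{main}.

\begin{lem}\label{witness}
In $\bL[A]$, $(z,1)$ has a witness if and only if $z\in I$, and $(z,0)$ has a witness if and only if $z\notin I$.
\end{lem}

\begin{proof}
Write $I(z)=1$ if $z\in I$, and $I(z)=0$ otherwise.

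First we find a witness for $(z,I(z))$. Fix $\mu$ with $z\in M_\mu$. Let $U=(K,h)$ be $M_\mu$-generic for some $\bbU_\theta$, and fix one of its indices $i$. Using $h$, canonically form a real $x$ coding the seeds of the codes $u^K_{i,s}$ for $s\in\{0\}\cup\Pi(z,I(z))$. Then $x\in M_\mu[K\setminus c][h]$ for every unused coordinate $c=(i',s')$ with $s'>0$. So $\{2n+1:n\in x\}$ is permitted for $(\bm_\mu,U)$. By Lemma \ref{saturate}, $\bL[A]$ contains a real $x$ of this form. By Lemma \ref{prop}, with $\beta'=\kappa$, it is a witness for $(z,I(z))$.

Now suppose, toward a contradiction, that $x$ is a witness for $(z,k)$ with $k\neq I(z)$. Fix $\mu>\omega_2$ with $x,z\in M_\mu$, and write $G_{<\mu}=(K,h)$. As $\kappa$ is inaccessible in $\bL[x]$, we have $\bL_\kappa[x]\models\ZFC$. Collapsing a countable elementary submodel shows that $\bL_\kappa[x]\models\psi(x,s)$ for every $s\in\Pi(z,k)$. So $\bL[x]$ contains a code $u_0$ and codes $u_s$, for $s\in\Pi(z,k)$, such that $(u_0,u_s)$ has type $s$.

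By Lemma \ref{chain}, $A\cap\mu$ is permitted for $(\bm_0,G_{<\mu})$. For each index $i$ of $K$, fix a real $z_i$ as in clause (\ref{local}) of Definition \ref{permit}. That clause involves fewer than $\kappa$ small partial orders. Choose $\theta$ above their sizes, above $\mu$ and the size of the forcing for $h$, and above the start of $u_0$. By Lemma \ref{ext} and genericity, we can also arrange that the sets $u^K_{i,0}(\theta)$ are pairwise distinct. There are two cases.
\begin{itemize}
\item If $u_0(\theta)=u^K_{i,0}(\theta)$ for some $i$, then this $i$ is unique. Since $(z,k)\neq(z_i,I(z_i))$, we can choose $s\in\Pi(z,k)\setminus\Pi(z_i,I(z_i))$. Let $K'=K\setminus(i,s)$.
\item Otherwise, choose any $s\in\Pi(z,k)$, and let $K'=K$.
\end{itemize}
In both cases $x$ lies in an extension of $\bL[K']$ by a partial order of size at most $\theta$. Also, $\gamma=\lab_\theta(u_0(\theta),s)$ satisfies the hypothesis of Lemma \ref{stat} for $K'$. Hence $\theta^+$ is regular and $S_\gamma$ is stationary in $\bL[x]$. But the closure points of $u_s$ in $B_\theta$ form a club in $\bL[x]$, and this club misses $S_\gamma$ because $(u_0,u_s)$ has type $s$. This is a contradiction.
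\end{proof}

\begin{remark}
The Ramsey property also fails at level $\Delta^1_3$ in our model, by a standard argument (see \cite{Ma}). For an infinite set $x=\{x_0<x_1<\cdots\}$, put $x\in Z$ if $\bigcup_n[x_{2n},x_{2n+1})\in I$. By Theorem \ref{tal}, every infinite set has an infinite subset in $Z$. Since $I$ is proper, removing the least element from a member of $Z$ gives a nonmember. So $Z$ has no homogeneous set.
\end{remark}

\begin{remark}
We do not know whether the nonmeager filter in Theorem \ref{main} can be replaced by a medial limit. Indeed, we do not know whether $\ZF+\DC$ and the measurability of all sets of reals are consistent with a finitely additive probability measure on $\mathcal P(\omega)$ that vanishes on finite sets.
\end{remark}

\end{document}
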